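\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Ar}{Ar}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\cn}{cn}

\begin{document}
\title[The CMC torus of least area]{The Least Area of a Constant Mean Curvature Torus in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A constant mean curvature (CMC) torus in Euclidean 3-space is encoded by a hyperelliptic spectral curve satisfying transcendental periodicity conditions. Such tori exist in every spectral genus $g\geq2$. We determine the smallest of them: the three-lobed Wente torus is the only immersed torus of constant mean curvature $H$ with $H^2\Area<40\pi/3$. For the proof we attach to each CMC torus an integer $d$, the degree of a map from one half of its spectral curve to the dual torus, and show that $H^2\Area\geq 8\pi d/3$. The periodicity conditions force $d\geq5$ whenever $g\geq3$. The remaining tori have spectral genus two and are handled by Whitham deformations.
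\end{abstract}

\maketitle

\section{Introduction}

The first constant mean curvature (CMC) tori in $\R^3$ were found by Wente \cite{We} and made explicit by Abresch \cite{Ab} and Walter \cite{Wa}. All CMC tori were then described in terms of a hyperelliptic spectral curve, a line bundle on it and a Sym point \cite{PS,Hi,Bo}. The genus $g$ of the curve can be any integer $g\geq2$ \cite{EKT,Ja}. The curves which occur are singled out by transcendental periodicity conditions. Carberry and Schmidt \cite{CS} showed that they are dense in a large part of the locus where a Sym point exists, and together with Kilian and Klein \cite{CKKS} they parameterised this locus for $g=2$.

This description does not say which CMC torus is the smallest. The natural measure of size is the Willmore energy $H^2\Area$, and the natural candidate is the three-lobed Wente torus, for which it is about $40.2\approx12.8\pi$. A CMC torus is never embedded \cite{Al}, so the inequality of Li and Yau \cite{LY} gives the lower bound $8\pi$. The quaternionic Pl\"ucker formula of Ferus, Leschke, Pedit and Pinkall \cite{FLPP} gives the lower bound $\frac\pi4((g+2)^2-1)$. This exceeds the energy of the Wente torus only for $g\geq6$, and for $g=3,4,5$ the periodicity conditions have not been solved explicitly.

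We prove that \emph{the three-lobed Wente torus is the only CMC torus in $\R^3$ with $H^2\Area<40\pi/3$}. In particular it is the unique CMC torus of least area for given $H$. No symmetry is assumed and the spectral curve may be singular.

The argument takes place on the part $X^+$ of the spectral curve over the unit disc. One of the two Floquet exponents maps $X^+$ holomorphically to the dual torus. The classical residue formula for the area \cite{Hi,Bo} then becomes the sum of a topological degree $d$ and the area enclosed by a plane curve. We bound the second term by half of the total, and we bound $d$ by studying harmonic functions on $X^+$. The bounds on $d$ for $g\geq4$ are real analogues of the inequality of Treibich and Verdier \cite{TV} for hyperelliptic tangential covers, and the power sums in their proof are those of the rational KdV solutions \cite{AM}. In genus two we rely on \cite{CKKS} and on the Whitham deformations of \cite{CS}. The behaviour of the Willmore energy along such deformations has recently been studied in \cite{HOS}.

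Section~\ref{sec:curves} recalls the spectral data and defines $d$. Theorem~\ref{thm:area} in section~\ref{sec:area} bounds the area from below by $8\pi d/3$. In section~\ref{sec:harmonic} we express the periodicity conditions through harmonic functions and deduce that $d\geq5$ for $g\geq4$. Genus three needs a different argument, given in section~\ref{sec:three}, and genus two is treated in section~\ref{sec:two}. Section~\ref{sec:main} estimates the area of the Wente torus and concludes with the main result, Theorem~\ref{thm:main}.

\section{Spectral curves of constant mean curvature tori}\label{sec:curves}

Let $f:\C/\Lambda\to\R^3$ be a conformal immersion with $H=1$, in a coordinate $z$ for which the Hopf differential is $\frac12dz^2$. The metric is $e^{2u}|dz|^2$ with $\Delta u+2\sinh2u=0$. We write $A$ for the Euclidean area of $\C/\Lambda$ and $\langle\,\cdot\,\rangle$ for mean values over it. The area of $f$ is
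\[
W=A\E,\qquad\E=\langle e^{2u}\rangle=\langle\cosh2u\rangle\geq1 .
\]
The equation for $u$ is the compatibility condition of
\begin{equation}\label{eq:lax}
\psi_z=\frac12\begin{pmatrix}u_z&it^{-1}e^{-u}\\ it^{-1}e^{u}&-u_z\end{pmatrix}\psi,\qquad
\psi_{\bar z}=\frac12\begin{pmatrix}-u_{\bar z}&ite^{u}\\ ite^{-u}&u_{\bar z}\end{pmatrix}\psi ,
\end{equation}
which up to gauge depends only on $\lambda=t^2$. The following facts are from \cite{PS,Hi,Bo}, in the notation of \cite[Section 2]{CS}.

Let $\Hm^g$ be the set of polynomials $a$ of degree $2g$ with distinct roots, $|a(0)|=1$ and $\lambda^{-g}a>0$ on $S^1$. The polynomial Killing field of least degree has no zeros in $\C^*$. Its eigenvalues define a curve $y^2=\lambda a(\lambda)\tilde a(\lambda)^2$, where $a\in\Hm^g$ and the roots of $\tilde a$ are symmetric in $S^1$ and avoid $S^1\cup\{0\}$. The spectral curve is called smooth if $\tilde a$ is constant. We always work with the normalisation
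\[
X:\ y^2=\lambda a(\lambda),
\]
and call its genus $g$ the spectral genus. Let $\sigma$ be the hyperelliptic involution, $x_0$ the point over $\lambda=0$ and $x_1,x_2$ the points over the Sym point $\lambda=1$.

Each point of $X$ over $\C^*$ gives a solution of \eqref{eq:lax} with
\[
\psi(z+\omega)=\exp\bigl(\tfrac i2(k^*\omega+k\bar\omega)\bigr)\psi(z)\qquad(\omega\in\Lambda).
\]
Put $L=\{v\in\C\mid\Re(\bar v\omega)\in\pi\Z\text{ for all }\omega\in\Lambda\}$, so that $\C/2L$ has area $4\pi^2/A$. The pair $(k,k^*)$ is holomorphic and is defined up to adding $(v,\bar v)$ with $v\in2L$. Modulo this ambiguity it is odd under $\sigma$, and over $S^1$ we have $k^*=\bar k$. The logarithmic derivatives of the multipliers span the real plane of differentials $b\,d\lambda/(\lambda y)$, $b\in\B_a$, with purely imaginary periods. That $f$ closes up means that
\begin{equation}\label{eq:sym}
k(x_1)\in L,\qquad dk(x_1)=0 .
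\end{equation}
Thus $a$ lies in the set $\Sm^g_1$ where $\lambda=1$ is a common root of $\B_a$. By \cite[Theorem 3.2]{CS} this forces $g\geq2$. By the same theorem $\deg\gcd(\B_a)\leq1$ for all $a\in\Hm^2$.

At $x_0$ we use $t$ as a local coordinate. Write $\psi=(e^{-u/2}\phi_1,e^{u/2}\phi_2)$. Then $\phi_2/\phi_1=1+O(t)$, and \eqref{eq:lax} gives $(\log\phi_1)_z=\frac i{2t}+O(1)$ and $(\log\phi_1)_{\bar z}=\frac{it}2e^{2u}+O(t^2)$. Taking mean values,
\begin{equation}\label{eq:asym}
k^*=t^{-1}+O(1),\qquad k=\E t+O(t^2).
\end{equation}

Let $X^+=\{|\lambda|\leq1\}\subset X$, with interior $X^\circ$. It has one boundary circle if $g$ is even and two if $g$ is odd. Let $\Gamma(\theta)$, $0\leq\theta\leq2\pi$, be a branch of $k$ along the boundary over $\lambda=e^{i\theta}$, starting at $x_1$. Extend it to $[0,4\pi]$ by $\dot\Gamma(\theta+2\pi)=-\dot\Gamma(\theta)$. The result is a closed plane curve $\Gamma$ which is symmetric about a point, its \emph{centre}. We write $\Ar(\Gamma)$ for its signed area.

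For even $g$ the curve $\Gamma$ is a lift of $k|_{\partial X^+}$. For odd $g$ we replace $x_1,x_2$ by their half circles of directions and join these by a band. By \eqref{eq:sym}, $k$ extends to the band as a constant in $\C/2L$, and on the new boundary it again lifts to $\Gamma$. In both cases we attach a disc and extend this lift over it. We obtain a closed oriented surface $\hat X$ of genus $m=\lceil g/2\rceil$ and a map $k:\hat X\to\C/2L$. We define $d$ to be the degree of this map.

\section{Area and the degree of the spectral curve}\label{sec:area}

The function $P=k^*-\bar k$ is single-valued on $X^+$, vanishes on the boundary and equals $t^{-1}+O(1)$ at $x_0$. For $1$-forms we write $(\beta,\beta')=\frac i2\int_{X^+}\beta\wedge\bar\beta'$.

\begin{lemma}\label{lem:reproduce}
Let $\beta$ be a meromorphic differential on $X^+$ with $\beta=(\beta_0+O(t))dt$ at $x_0$, and suppose that $P\beta$ is bounded near each pole of $\beta$. Then $(\beta,dk)=\pi\beta_0$. In particular $\|dk\|^2=\pi\E$.
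\end{lemma}

\begin{proof}
We have $\beta\wedge d\bar k=d(P\beta)$. In Stokes' theorem only a small circle about $x_0$ contributes. For the last claim use \eqref{eq:asym}.
\end{proof}

\begin{theorem}\label{thm:area}
We have $|\dot\Gamma|\leq\frac12\sqrt\E$ and
\begin{equation}\label{eq:area}
W=4\pi d+\frac A\pi\Ar(\Gamma).
\end{equation}
Moreover $d\geq0$ and $W\geq 8\pi d/3$.
\end{theorem}

\begin{proof}
Integrate the area form of $\C/2L$ over $\hat X$. This gives $\pi\E-\Ar(\Gamma)=4\pi^2d/A$, which is \eqref{eq:area}.

For $t=e^{i\theta/2}$ the system \eqref{eq:lax} is unitary, so we may take $|\psi|=1$. Write $2\bar\psi_1\psi_2=n_1+in_2$, so that $n_1^2+n_2^2\leq1$. Differentiate the second equation in \eqref{eq:lax} with respect to $\theta$, take the inner product with $\psi$ and average over the torus. We find
\[
\dot\Gamma=\tfrac i2e^{i\theta/2}c(\theta),\qquad c=c'+ic'',\quad c'=\langle n_1\cosh u\rangle,\quad c''=\langle n_2\sinh u\rangle .
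\]
This holds on $[0,4\pi]$ if $c$ is extended with period $2\pi$. Put $\E'=\langle\cosh^2u\rangle$ and $\E''=\langle\sinh^2u\rangle$, so that $\E'+\E''=\E$. By the Cauchy--Schwarz inequality
\begin{equation}\label{eq:ellipse}
c'^2/\E'+c''^2/\E''\leq1,
\end{equation}
and hence $|c|^2\leq\E$. In terms of Fourier coefficients,
\[
\Ar(\Gamma)=\pi\sum_{l\in\Z}\frac{|c_l|^2}{2l+1}.
\]
Therefore $\Ar(\Gamma)\leq\pi\E$, that is $d\geq0$. On the other hand
\[
|c_l|^2\leq\E\bigl(|c'_l|^2/\E'+|c''_l|^2/\E''\bigr).
\]
The functions $c'$ and $c''$ are real, so the negative frequencies carry at most half of their squared norms. Now \eqref{eq:ellipse} gives $\sum_{l<0}|c_l|^2\leq\E/2$. Hence $\Ar(\Gamma)\geq-\pi\E/2$, and \eqref{eq:area} yields $W\geq4\pi d-W/2$.
\end{proof}

For even $g$ neither the definition of $d$ nor this theorem uses \eqref{eq:sym}.

\section{Harmonic functions on half of the spectral curve}\label{sec:harmonic}

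The coordinate $\zeta=i(1+\lambda)/(1-\lambda)$ takes the unit disc to the upper half plane and the Sym point to $\infty$. In it $X$ has the equation
\[
Y^2=q_0q_1\cdots q_g,\qquad q_j=(\zeta-\eta_j)(\zeta-\bar\eta_j),\quad\Im\eta_j>0,
\]
where $\eta_0=\zeta(x_0)$. Let $B=\partial X^+\setminus\{x_1,x_2\}$. For a real polynomial $p$, the multivalued harmonic function $h=\Im\int p\,d\zeta/Y$ is locally constant on $B$. We normalise it to be odd near $x_0$.

The \emph{periods} of $h$ are the integrals of $dh$ over closed curves and over arcs with ends on $B$. Modulo homology these curves form a free group of rank $g+1$. We call $h$ \emph{integral} if its periods are integers. The period along a small arc about $x_1$ is the \emph{jump} $j(h)$.

If $\deg p\leq g$ then $h$ is locally bounded, so by the maximum principle it is determined by its periods. By counting dimensions, all periods occur. For these $h$ the jump vanishes exactly when $\deg p\leq g-1$. By Lefschetz duality $h$ corresponds to a chain $C$ with boundary $\pm j(h)(x_1-x_2)$ such that
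\[
[h,k]:=\int_{X^+}dh\wedge dk=\int_Cdk .
\]
Integral functions correspond to integral chains, so for them $[h,k]\in2L$ by \eqref{eq:sym}. If $dh=\Im\beta$, then Lemma~\ref{lem:reproduce} gives
\begin{equation}\label{eq:recip}
[h,k]=-\pi\bar\beta_0 .
\end{equation}

The functions with $\deg p\leq2m-1$ extend to $\hat X$. They are constant on the disc, and on the band they depend only on the direction at $x_1$. They represent $H^1(\hat X;\R)$, and $[h,k]$ is the cup product. Let $\Pi\subseteq2L$ be the group of periods of $k$ on $\hat X$, and put
\[
\varphi=\frac{q_0\,d\zeta}Y=\sqrt{\frac{q_0}{q_1\cdots q_g}}\,d\zeta .
\]
This differential has a double zero at $x_0$ and no other zero with $\zeta\neq\infty$ in $X^+$.

\begin{lemma}\label{lem:closing}
\begin{enumerate}
\item[(i)] The functions $\Im\int p\varphi$ with $\deg p\leq g-2$ are spanned by integral ones. So are those with $\deg p\leq2m-3$.
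\item[(ii)] There is a real $p$ of degree $g-1$ such that $F=\Im\int p\varphi$ is single-valued and vanishes on $B$.
\item[(iii)] Let $h_0,\ldots,h_{2m-3}$ be a basis of the integral functions with $\deg p\leq2m-3$. Let $d_0$ be the absolute value of the Pfaffian of their cup products, with $d_0=1$ if $g=2$. Then $d=d_0[2L:\Pi]$.
\item[(iv)] Let $g$ be even, and let $j_0>0$ generate the jumps of the integral functions in {\rm(i)}. Then $\Pi$ has index $j_0$ in the group $\{[h,k]\mid h\text{ integral}\}\subseteq2L$. In particular $d\geq d_0j_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf(i):} The differential $p\,d\zeta/Y$ vanishes at $x_0$ exactly when $q_0$ divides $p$. By \eqref{eq:recip} the two spaces are therefore kernels of the rational map $h\mapsto[h,k]$.

{\bf(ii):} By counting dimensions there is a polynomial of degree $g+1$ whose function $F$ has no periods. By \eqref{eq:sym}, $P$ vanishes to second order at $x_1$ and $x_2$, so \eqref{eq:recip} applies to $F$. Stokes' theorem gives $[F,k]=0$, and so the polynomial is divisible by $q_0$.

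{\bf(iii):} The components of $dk$ in a basis of $\Pi$ span a primitive sublattice of $H^1(\hat X;\Z)$. Its orthogonal complement is spanned by the $h_i$. In a unimodular lattice two such sublattices have the same discriminant. Hence $k:\hat X\to\C/\Pi$ has degree $\pm d_0$, and $d\geq0$.

{\bf(iv):} The jump maps the integral functions onto $\Z$ with kernel $H^1(\hat X;\Z)$. It maps the kernel of $h\mapsto[h,k]$ onto $j_0\Z$.
\end{proof}

The double zero of $\varphi$ forces sums of these functions to take some values many times.

\begin{lemma}\label{lem:local}
Let $X'$ be $X^\circ$ with finitely many points other than $x_0$ removed. Let $\varphi'$ be an odd holomorphic differential on $X'$ whose only zero is a double zero at $x_0$. Let the components of $h$ be the functions $\Im\int p\varphi'$, for $p$ in a basis of the real polynomials of degree at most $2n-1$, and put
\[
\Phi(x^1,\ldots,x^n)=h(x^1)+\cdots+h(x^n).
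\]
Then off a proper analytic subset the Jacobian of $\Phi$ is nonzero and of one sign. There is an open set of values each of which is taken at least $(2n+1)\,n!$ times.
\end{lemma}

\begin{proof}
A real polynomial of degree at most $2n-1$ cannot have $n$ roots in the upper half plane. Hence the Jacobian is nonzero on the connected set where the $\zeta(x^i)$ are distinct and different from $\eta_0$.

For the same reason, in the coordinate $s=\sqrt{\zeta-\eta_0}$, a real linear change of the target $\R^{2n}\cong\C^n$ achieves
\[
h=(s^3,s^5,\ldots,s^{2n+1})+O(|s|^{2n+3}).
\]
Replace $s$ by $\epsilon s$ and divide each component by the appropriate power of $\epsilon$. As $\epsilon\to0$ the map $\Phi$ then converges in $C^1$ to $\Phi_0=(\pi_3,\pi_5,\ldots,\pi_{2n+1})$, where $\pi_l=\sum_is_i^l$. It suffices to find a value with $(2n+1)\,n!$ regular preimages under $\Phi_0$.

The diagonal Pad\'e approximant of the exponential function \cite{BG} has the form
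\[
\prod_{i=1}^n\frac{1+s_iw}{1-s_iw}=e^w+cw^{2n+1}+\cdots,\qquad c\neq0.
\]
Its numerator has $n$ simple roots and is prime to its denominator, so the $s_i^2$ are distinct and nonzero. Thus $(s_1,\ldots,s_n)$ is a regular point of $\Phi_0$. Taking logarithms gives $\pi_1=\frac12$ and $\pi_3=\cdots=\pi_{2n-1}=0$. Now permute the $s_i$ and multiply them by a common $(2n+1)$-th root of unity. The resulting points are distinct because $\pi_1\neq0$, and they have the same image.
\end{proof}

\begin{theorem}\label{thm:five}
If $g\geq5$ then $d\geq2m-1\geq5$.
\end{theorem}

\begin{proof}
Take $n=m-1$ and $h=(h_0,\ldots,h_{2m-3})$. Then $\Phi$ is a continuous map $\hat X^n\to(\R/\Z)^{2n}$ of degree $\pm n!\,d_0$. The set $h(\hat X\setminus X^\circ)$ is a point or a circle. So almost every value has only regular preimages, all in $(X^\circ)^n$ and of the same sign. Lemma~\ref{lem:local} gives $d_0\geq2n+1$.
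\end{proof}

For $g=4$ we also use the function $F$. We state the count so that it covers a singular curve which will arise in section~\ref{sec:two}. In case (a) let $g=4$, $X'=X^\circ$ and $\varphi'=\varphi$. In case (b) let $g=2$, let $x_*\in X^\circ$ not be a branch point, and put
\[
X'=X^\circ\setminus\{x_*,\sigma x_*\},\qquad\varphi'=\varphi/q_*,\qquad q_*=(\zeta-\zeta(x_*))(\zeta-\overline{\zeta(x_*)}).
\]
In both cases $F=\Im\int p\varphi'$ with $p$ a real cubic.

\begin{lemma}\label{lem:four}
Let $h_0,h_1,h_2$ be functions $\Im\int p\varphi'$, the first two given by a basis of the real polynomials of degree at most one and the third by a quadratic. Suppose that $h_1$ and $h_2$ are integral. Suppose that $h_0$ is integral in case {\rm(a)} and is a difference of Green's functions in case {\rm(b)}. Let $e$ be the degree of $h=(h_0,h_1)$ as a map onto $(\R/\Z)^2$ or $\R\times\R/\Z$ respectively. Then $e\,|j(h_2)|\geq5$.
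\end{lemma}

\begin{proof}
Collapse $\partial X^+$ to a point $o$. Then $h$ is a proper map of $X'\cup\{o\}$, and by Lemma~\ref{lem:local} with $n=1$ a generic value has $e$ preimages. For generic $v$ consider the surface
\[
Z_v=\{(x,x')\mid h(x)+h(x')=v\}.
\]
It has $2e$ marked points at which $x=o$ or $x'=o$. Off these we have the map
\[
G=\bigl(h_2(x)+h_2(x'),\,F(x)+F(x')\bigr)\in\R/\Z\times\R .
\]
By Lemma~\ref{lem:local} with $n=2$, the preimages under $G$ of a generic point all have the same sign, and for suitable $v$ and a suitable point there are at least ten.

In case (b), $Z_v$ has finitely many ends, at which $\{x,x'\}$ tends to $\{x_*,\sigma x_*\}$. The map $G$ converges at each of them, because near these two points $h_2$ is a combination of $h_0$ and $h_1$ up to a continuous function. Remove small discs about the ends and the marked points. The number of preimages of a generic point is then, up to sign, the intersection number of the images of the boundary loops with the vertical ray above that point.

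The ends contribute nothing. On a loop about a marked point with $x=o$, the point $x$ runs once along $\partial X^+$ while $x'$ is nearly constant. Near $x_1$, up to small errors, $h_2$ is an affine function of $\arg\zeta$ and $F$ is a multiple of $\Im\zeta$. So $h_2$ stays near a constant modulo $\Z$, except on two arcs where $|F|$ is very large. On these it changes by $\pm j(h_2)$, and $F$ is positive on only one of them. Each marked point therefore contributes $\pm j(h_2)$, and $2e\,|j(h_2)|\geq10$.
\end{proof}

\begin{theorem}\label{thm:four}
If $g=4$ then $d\geq5$.
\end{theorem}

\begin{proof}
Apply case (a) with $e=d_0$ and $j(h_2)=j_0$, and use Lemma~\ref{lem:closing}(iv).
\end{proof}

\section{Spectral genus three}\label{sec:three}

For $g=3$, Lemma~\ref{lem:local} gives only $d\geq3$. We first show that $\Im\int\varphi$ cannot be single-valued. For later use we allow $\eta_3$ to be real. In that case the double cover is branched only at $\eta_0,\eta_1,\eta_2$, and $\varphi$ has simple poles on the boundary over $\eta_3$.

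\begin{lemma}\label{lem:tripod}
Let $\varphi=\sqrt{q_0/(q_1q_2q_3)}\,d\zeta$ with $\Im\eta_3\geq0$, and let $p$ be a real quadratic. Suppose that $F=\Im\int p\varphi$ is single-valued and vanishes on $B$. Then $h=\Im\int\varphi$ is not single-valued.
\end{lemma}

\begin{proof}
Suppose it is. Then $|h|$ is a function of $\zeta$, equal to a positive constant on the real axis away from $\eta_3$. Its zero set is a graph with three edges at $\eta_0$, one edge at each of $\eta_1,\eta_2,\eta_3$ and no other vertex. By the maximum principle it has no cycles. So it is a tripod whose legs $L_j$ join $\eta_0$ to $\eta_j$, and along each leg $\varphi$ is real and of one sign.

Translate $\zeta$ and rescale $p$ so that $p=\zeta^2+p_0$. Since $F$ has no jump, $p\varphi$ has no residue at $\infty$, which means that
\begin{equation}\label{eq:balance}
\Re\eta_0=\Re(\eta_1+\eta_2+\eta_3).
\end{equation}
As $F$ is odd, it vanishes at both ends of each leg. Hence $\int_{L_j}\Re\zeta\,\Im\zeta\;\varphi=0$. So each leg either lies in the imaginary axis $I$, or has points on both sides of it.

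Consider the odd polynomial $N(r)=\Im(q_0\,\overline{q_1q_2q_3})(ir)$. By \eqref{eq:balance} its coefficient of $r^7$ vanishes.

If $N\equiv0$, then the tripod is symmetric in $I$ and $\eta_0\in I$. Two of its legs are then mirror images of each other. They cannot meet $I$ again without meeting each other, which is a contradiction.

Otherwise $N$ has at most two positive roots. Between two zeros of $|h|$ on $I$ there is a maximum of $|h|$ along $I$. There $(\varphi/d\zeta)^2$ is real, and so $N$ vanishes. Thus the tripod meets the positive imaginary axis in at most three points. It follows that each leg crosses it exactly once and that $\eta_0\notin I$. Then $\Re\eta_j\Re\eta_0\leq0$ for $j=1,2,3$, contrary to \eqref{eq:balance}.
\end{proof}

\begin{theorem}\label{thm:three}
If $g=3$ then $d\geq d_0\geq5$.
\end{theorem}

\begin{proof}
We assume that $d_0\leq4$ and reach a contradiction in five steps. We write $c'$ and $C$ for various positive constants.

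\medskip\noindent{\bf1. A flat structure on $X^\circ$:}
Choose the integral basis $h_0,h_1$ with $j(h_0)=0$, and let $n=|j(h_1)|$. After an affine change of $\zeta$, and after rescaling $\varphi$ and $F$ and possibly changing the sign of $h_1$, we have
\[
dh_0=\Im\varphi,\qquad dh_1=\Im(\zeta\varphi),\qquad dF=\Im\bigl((\zeta^2+p_1\zeta+p_0)\varphi\bigr).
\]
Since $\zeta^2=2\zeta\Re\zeta-|\zeta|^2$,
\begin{equation}\label{eq:gradF}
dF=(p_0-|\zeta|^2)\,dh_0+(p_1+2\Re\zeta)\,dh_1 .
\end{equation}
The odd map $h=(h_0,h_1):X^\circ\to\R^2/\Z^2$ has $d_0$ points in a generic fibre. It is an orientation reversing local diffeomorphism except at $x_0$, where it has local degree three. We give $X^\circ$ the induced flat metric. All of $B$ is mapped to a single point $s=(s_0,s_1)$, and $2s=0$. Let $\ell$ be the circle $h_0=s_0$.

The level curves of $h_0$ in $X^\circ$ are compact; call them leaves. Since $\varphi$ has no zeros on $\partial X^+$, the function $T=h_0-s_0$ is a positive defining function for one boundary circle $\partial_+$. Let $\partial_-=\sigma\partial_+$. Next to $\partial_\pm$ lies a maximal open cylinder $U_\pm$ of closed leaves, each covering its image $n$ times. These cylinders end at the singular leaf through $x_0$. Their complement $K$ is a compact $\sigma$-invariant union of leaves onto which $X^\circ$ retracts. By Lemma~\ref{lem:tripod}, $h_0$ has a nonzero period on $K$, so $h_0(K)=\R/\Z$.

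\medskip\noindent{\bf2. Behaviour at the boundary:}
Near $\partial_+$ we use the coordinates $T$ and $S=h_1-s_1\in\R/n\Z$. Near the point of $\partial_+$ over $\infty$ put $\varepsilon=-1/\zeta=|\varepsilon|e^{i\vartheta}$. There $\varphi=(c+O(\varepsilon))d\varepsilon$, with real Taylor coefficients and $c=n/\pi$. Integrating,
\[
T=c\Im\varepsilon\,(1+O(\varepsilon)),\qquad S=-c\vartheta+O(\Im\varepsilon),\qquad F=\frac{c\sin\vartheta}{|\varepsilon|}+O(\Im\varepsilon).
\]
Along the rest of $\partial_+$ both $S$ and $F$ are $O(T)$. This has three consequences as $T\to0$.
\begin{enumerate}
\item[(a)] We have $|F|\leq CT(1+|\zeta|^2)$, and $F\to+\infty$ unless $S\to0$.
\item[(b)] Uniformly, $T\zeta=c\,e^{iS/c}\sin(S/c)+o(1)$. The first term on the right is injective on $\R/n\Z$.
\item[(c)] Let $\Im\zeta'>0$, and let $l$ be the linear function of $(T,S)$ whose differential is \eqref{eq:gradF} at $\zeta'$. Then $F-l\geq c'(T+|S|)$ for small $T$ and $|S|$.
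\end{enumerate}
For (c), note that $F/(T+|S|)\to\infty$ as $\varepsilon\to0$. Along the rest of $\partial_+$, the differential $d(F-l)=\Im\bigl((\zeta-\zeta')(\zeta-\bar\zeta')\varphi\bigr)$ is a positive multiple of $dT$.

\medskip\noindent{\bf3. The surface of pairs:}
Let $Z$ be the closure in $X^\circ\times X^\circ$ of the set of pairs $x\neq x'$ with $h(x)=h(x')$, and let $G=F(x)-F(x')$. Because $d_0\leq4$, at most one point other than $x_0$ lies over $0$. Such a point is fixed by $\sigma$, so $F$ vanishes at it. Hence \emph{$G=0$ at every pair involving $x_0$.} This is the main use of our assumption.

The set $Z_+=\{G>0\}$ is thus a smooth flat surface with local coordinates $h$. Writing $\zeta'=\zeta(x')$, we have by \eqref{eq:gradF}
\begin{equation}\label{eq:gradG}
\nabla G=\bigl(|\zeta'|^2-|\zeta|^2,\ 2\Re(\zeta-\zeta')\bigr).
\end{equation}
This vanishes only at the finitely many pairs with $x'=\sigma x$. There the Hessian of $G$ is twice that of $F$. It has negative determinant, because $\zeta\mapsto(-|\zeta|^2,2\Re\zeta)$ is an orientation preserving local diffeomorphism and $h$ reverses orientation. So all critical points are nondegenerate saddles. The isometry $\iota(x,x')=(\sigma x',\sigma x)$ preserves $G$, fixes each saddle and acts as $-1$ near it. In particular it exchanges the two descending separatrices of each saddle.

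\medskip\noindent{\bf4. The descending gradient flow:}
Outside a compact subset of $Z$, $|\nabla G|$ is bounded away from zero. If only one of $x,x'$ is near the boundary, this is clear from \eqref{eq:gradG}. If both are, they lie near the same boundary circle and their coordinates $S$ differ by an integer which is nonzero modulo $n$. Then (b) even gives $|\nabla G|\geq c'/T$.

A descending trajectory in $Z_+$ which is not relatively compact in $Z$ therefore has finite length. It cannot tend to an end of the second kind, since $\int dT/T$ diverges. Suppose that $x\to\partial_+$ and $x'\to x_s\in X^\circ$. As $G$ is monotone, $F(x)$ converges. If its limit were nonzero, then (a) and \eqref{eq:gradG} would again give $|\nabla G|\geq c'/T$. So $F(x)\to0$ and $S\to0$, and $x_s$ lies over $s$. Near such an end, (c) gives
\begin{equation}\label{eq:sink}
G\geq-F(x_s)+c'|h-s| .
\end{equation}
We call such an end a \emph{sink} if $F(x_s)\leq0$, and we also call its image under $\iota$ a sink. At the ends with $x$ and $x'$ interchanged the reverse inequality holds, so they are not limits of descending trajectories. By \eqref{eq:sink}, the points near a sink at which $G$ is close to its limiting value form an open subset of $Z_+$ which flows into that sink.

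When a trajectory runs into a saddle, we continue it along either separatrix. Every trajectory in $Z_+$ then either tends to a sink, or approaches a point of $Z$ with $G=0$. Because of the symmetry $\iota$, which of the two happens does not depend on the choices made. Let $Z_s$ be the set of points for which the first happens. It is open.

Let $z_*\in Z$ with $G(z_*)=0$. On a small annular neighbourhood of $z_*$ the gradient is bounded below, so crossing this annulus lowers $G$ by a definite amount. Hence no point sufficiently close to $z_*$ belongs to $Z_s$. It follows that $Z\setminus Z_s$ is open as well. Consequently \emph{no path in $Z$ leads from a sink to a pair involving $x_0$.}

\medskip\noindent{\bf5. Such a path exists:}
Let $D$ be a small half disc at $s$ on the side $T>0$ of $\ell$. We claim that $D$ has a lift contained in $K$ whose centre $x_s$ satisfies $F(x_s)\leq0$.

Suppose first that $x_0$ does not lie over $\ell$. Then some leaf over $\ell$ lies in the interior of $K$. It contains a point $x$ over $s$, and we may take $x_s=x$ or $x_s=\sigma x$.

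Now suppose that $x_0$ lies over $\ell$. The interior $X^\circ$ has $d_0-n\geq3$ sheets over $\ell$, so $d_0=4$ and $n=1$. The cylinders $U_\pm$ have integer height, and this height is one because $K$ has positive area. Of the four lifts of $D$, one adjoins $\partial_+$, one lies in $U_-$ and two lie in $K$. The centres of the last three, counted with multiplicity, form a $\sigma$-invariant set. So at least two of them have $F\leq0$, and the claim follows.

This lift and the lift adjoining $\partial_+$ define a sink. Start near it and increase $T$ until one of $x,x'$ first meets the singular leaf. Until then $x$ stays in $U_+$ and $x'$ stays in $K$, so neither reaches the boundary. Then move along the leaves until one of the two points arrives at $x_0$. This contradicts step 4.
\end{proof}

\section{Spectral genus two}\label{sec:two}

Every $a\in\Hm^2$ is the spectral curve of a doubly periodic solution $u$. It is unique up to translation if the spectral curve is required to be smooth. Let $\Lambda_0$ be the lattice for which $2L=\Pi$, so that $d=1$. By Theorem~\ref{thm:area} the area of a fundamental domain of $\Lambda_0$ is
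\begin{equation}\label{eq:W0}
W_0(a)=\frac{4\pi\|dk\|^2}{N}=4\pi\Bigl(1+\frac{\Ar(\Gamma)}N\Bigr),\qquad N=\pi\E-\Ar(\Gamma),
\end{equation}
where $N$ is the area of $\C/\Pi$. A CMC torus with $g=2$ has $d=[\Lambda_0:\Lambda]$ and $W=dW_0$. We use the following results from \cite[Sections 1 and 2]{CKKS}.
\begin{enumerate}
\item[(C1)] For $a\in\Sm^2_1$ let $\kappa$ be the vector from the centre of $\Gamma$ to $k(x_1)$. For a suitable basis $\omega_1,\omega_2$ of $\Lambda_0$, the map $a\mapsto\frac1\pi(\Re(\bar\kappa\omega_1),\Re(\bar\kappa\omega_2))$ is a diffeomorphism from $\Sm^2_1$ onto the open triangle with vertices $(0,0),(1,0),(0,1)$.
\item[(C2)] The polynomial $(\lambda-1)^4$ lies in the closure of $\Sm^2_1$.
\item[(C3)] The element $b\in\B_a$ with given $b(0)$ extends continuously to the closure of $\Hm^2$ in the space of quartics. On the normalisation of a limit curve, $b\,d\lambda/(\lambda y)$ has no poles over the multiple roots of $a$.
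\end{enumerate}
For a torus, $j_0$ is the order in $(\R/\Z)^2$ of the point in (C1), and $j_0$ divides $d$. Hence $d\geq3$. If $d=3$, then the point is $(\frac13,\frac13)$, so that $a$ and $\Lambda$ are uniquely determined.

Theorem~\ref{thm:area} is too weak when $d=4$, and we now improve it. Let $\Omega$ be the closed set of those $a\in\Hm^2$ for which $\Gamma$ either passes through its centre or has positive winding number about it. We first consider the ways in which a sequence can leave $\Hm^2$.

\begin{lemma}\label{lem:zero}
If a root of $a\in\Hm^2$ tends to $0$, then $\liminf W_0(a)\geq4\pi$.
\end{lemma}

\begin{proof}
Let $\lambda_1,\lambda_2$ be the roots in the unit disc, and put
\[
\beta=\frac{d\lambda}{\sqrt{\lambda\prod_j(\lambda-\lambda_j)(1-\bar\lambda_j\lambda)}},\qquad\chi=\prod_j(1-\bar\lambda_j\lambda)^{1/2}.
\]
The closed form $\gamma=\beta+\overline{\lambda\beta}$ vanishes along $\partial X^+$. So it defines a class in the two-dimensional space $H^1(\hat X;\C)$, and
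\[
J:=(\gamma,\gamma)=\|\beta\|^2-\|\lambda\beta\|^2>0 .
\]
By Lemma~\ref{lem:reproduce}, $(\lambda\beta,dk)=0$. This says that the cup product of $\gamma$ and $dk$ vanishes, so $dk$ is cohomologous to $\mu\gamma$ for some $\mu\in\C$. Then $N=|\mu|^2J$, and by the same lemma
\[
(\chi\beta,dk)=(\beta,dk)=(\gamma,dk)=\bar\mu J .
\]
The Cauchy--Schwarz inequality now gives $W_0/4\pi\geq J/\|\chi\beta\|^2$.

This quotient is the mean of $(1-|\lambda|^2)/|\chi|^2$ over the disc with respect to the density $|\lambda(\lambda-\lambda_1)(\lambda-\lambda_2)|^{-1}$. As $\lambda_1\to0$ the total mass tends to infinity, while the mass outside any neighbourhood of $0$ stays bounded. So the lower limit of the mean is at least one.
\end{proof}

\begin{lemma}\label{lem:nodal}
If $a\in\Omega$ tends to a quartic with a multiple root, then $\liminf W_0(a)\geq10\pi/3$. If $a\in\Hm^2$ tends to $(\lambda-1)^4$, then $\Gamma$ tends to a positively oriented circle.
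\end{lemma}

\begin{proof}
By (C3), $\E$ converges, and away from the multiple roots $dk$ converges to the corresponding differential on a curve of genus at most one. By Theorem~\ref{thm:area}, $\dot\Gamma$ is bounded. So $\Gamma$, suitably translated, converges uniformly and $\Ar(\Gamma)$ converges. If two roots merge inside the disc, then the limit is a unit circle with $\E=1$, and $W_0\to\infty$ by \eqref{eq:W0}.

Otherwise, after a rotation, the two roots in the disc tend to $e^{i\theta_*}$ and to some $\eta\in(0,1]$. Put $r=|e^{i\theta}-\eta|$. For $\theta_*<\theta<\theta_*+2\pi$ the normalisation \eqref{eq:asym} gives, in the limit and up to a constant unimodular factor,
\[
\dot\Gamma=\frac{\sqrt\eta}2\,\frac{\E-e^{i\theta}}r .
\]
If $\eta=1$ then $\E=1$, and taking $\theta_*=0$ proves the second claim. If $\eta<1$, then the period of $d(k+k^*)$ about $[\eta,1/\eta]$ is both real and imaginary, so it vanishes. Therefore $2\E=\lambda+\lambda^{-1}$ somewhere on this interval. In either case
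\[
\varrho:=\frac{2\eta}{1+\eta^2}\leq\frac1\E\leq1 .
\]

Up to a similarity, the limiting half of $\Gamma$ is one period of the graph of $-r/\eta$ over the variable $\xi$ given by $d\xi=r^{-1}(\E-\cos\theta)\,d\theta$. Let $\xi_0$ be the period and let $\bar r=2\pi\E/\xi_0$, which is the mean of $r$ with respect to $\xi$. With $r_*=r(\theta_*)$ we have
\[
\Ar(\Gamma)=\frac12\int(r-r_*)\,d\xi=\pi\E-\frac12r_*\xi_0 .
\]
Hence $W_0/4\pi\to\bar r/r_*$. Suppose that $r_*\geq\frac65\bar r$.

Since $a\in\Omega$, the value of $r$ half a period after $\theta_*$ is at least $r_*$. So the set $\{r\geq r_*\}=\{|\theta-\pi|\leq\theta_0\}$ has $\xi$-length at least $\xi_0/2$. On the other hand its $\xi$-length is at most $2\E(\theta_0+\sin\theta_0)/r_*$. Therefore $\theta_0+\sin\theta_0\geq3\pi/5$, which gives $\theta_0>1$ and $\cos\theta_0<0.55$.

Now $r^2=(1+\eta^2)(1-\varrho\cos\theta)$ and $\int r^{-1}\cos\theta\,d\theta\geq0$. By Taylor's formula to third order,
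\[
\frac1{\bar r}=\frac1{2\pi}\int\frac{1-\E^{-1}\cos\theta}r\,d\theta
\leq\frac1{2\pi}\int\frac{\sqrt{1-\varrho\cos\theta}}{\sqrt{1+\eta^2}}\,d\theta
\leq\frac{1-\varrho^2/16}{\sqrt{1+\eta^2}} .
\]
It follows that
\[
1+\varrho\cos\theta_0=\frac{r_*^2}{1+\eta^2}\geq1.44\Bigl(1+\frac{\varrho^2}8\Bigr).
\]
Thus $\cos\theta_0\geq0.44/\varrho+0.18\varrho\geq0.62$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:two}
The set $\Sm^2_1$ is contained in $\Omega$, and $W_0\geq10\pi/3$ on $\Omega$.
\end{theorem}

\begin{proof}
Let $a\in\Sm^2_1$. We claim that $\Gamma$ does not pass through its centre. It does not do so at the Sym point, by (C1). Suppose that it does at another point $x\in\partial X^+$, and put $\eta_3=\zeta(x)\in\R$. Let $h$ be the bounded harmonic function equal to $\pm\frac12$ on the two boundary arcs between $x$ and $\sigma x$. Then $[h,k]$ is, up to sign, the integral of $dk$ along one of these arcs, which is zero. By \eqref{eq:recip}, $dh$ is a multiple of $\Im\bigl(\varphi/(\zeta-\eta_3)\bigr)$. The function $F$ of Lemma~\ref{lem:closing}(ii) exists for every $a\in\Sm^2_1$, since its construction used only $dk(x_1)=0$. Together $h$ and $F$ contradict Lemma~\ref{lem:tripod}, and the claim is proved.

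The winding number of $\Gamma$ about its centre is therefore constant on the connected set $\Sm^2_1$. By (C2) and Lemma~\ref{lem:nodal} it equals one.

If the infimum of $W_0$ on $\Omega$ were less than $10\pi/3$, then by Lemmas~\ref{lem:zero} and~\ref{lem:nodal} it would be attained at some $a\in\Omega$. We show that $W_0$ has no local minimum on $\Omega$. Along a path in $\Hm^2$, compose $k$ with real linear maps so that its periods stay fixed, and put the centre of $\Gamma$ at the origin. This does not affect $\Ar(\Gamma)/N$. The variation $\delta\Gamma$ is then a Whitham deformation, and
\[
Q(\theta)=\det(\delta\Gamma,\dot\Gamma)
\]
is a real trigonometric polynomial of degree at most one. Every such polynomial occurs, subject only to vanishing at the common root of $\B_a$ if there is one \cite[Section 4]{CS}, \cite[Section 2]{HOS}. The variation of $\Ar(\Gamma)$ is $\int_0^{4\pi}Q\,d\theta$. So $Q=\cos(\theta-\theta_1)-1$ decreases $W_0$, for any $\theta_1$.

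If $\Gamma$ avoids its centre, then $a$ is an interior point of $\Omega$. We take $e^{i\theta_1}$ to be the common root, or any point if there is none.

If $\Gamma(\theta_1)=0$, then by the first part of the proof, applied after a rotation, $\B_a$ has no common root. So $\dot\Gamma(\theta_1)\neq0$ and all $Q$ occur. The curves for which $\Gamma$ passes through $0$ near $\theta_1$ then form a hypersurface contained in $\Omega$, with tangent space $\{Q(\theta_1)=0\}$. In both cases $W_0$ can be decreased within $\Omega$.
\end{proof}

It remains to exclude singular spectral curves when $d=3$.

\begin{lemma}\label{lem:smooth}
A CMC torus with $g=2$ and $d=3$ has a smooth spectral curve.
\end{lemma}

\begin{proof}
Suppose that $\tilde a$ has a root $\lambda(x_*)$ with $x_*\in X^\circ$. Each monodromy commutes with the Killing field, which does not vanish there. It is therefore locally a holomorphic combination of the Killing field and the identity, and the difference of its eigenvalues is divisible by $\tilde ay$. If $x_*$ were a branch point, then $dk$ and $dk^*$ would both vanish at $x_*$, giving a second common root of $\B_a$. So $x_*$ is not a branch point. All multipliers at $x_*$ are $\pm1$, that is $k(x_*)\in L$ and $P(x_*)=0$.

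Hence \eqref{eq:recip} also holds for the functions $\Im\int p\,d\zeta/(q_*Y)$ with $\deg p\leq4$. Those with $[h,k]=0$ are the functions $\Im\int p\varphi'$ with $\deg p\leq2$ from case (b) of Lemma~\ref{lem:four}. One of them is the difference $h_0$ of the Green's functions with poles $x_*$ and $\sigma x_*$, because $[h_0,k]=0$ by Stokes' theorem.

Next take an integral function with period one about $x_*$. It is dual to an integral chain whose boundary is a combination of $x_*-\sigma x_*$ and $x_1-x_2$. So its pairing with $k$ lies in $2L$. Since $d=j_0=3$, Lemma~\ref{lem:closing}(iv) shows that every element of $2L$ is the pairing of $k$ with an integral function which is regular at $x_*$. We may therefore correct our function so that its pairing vanishes.

Together with the function of jump $j_0=3$, it generates a lattice. Choose a basis $h_1,h_2$ of this lattice with $j(h_1)=0$, and let $e$ be the absolute value of the period of $h_1$ about $x_*$. Then $e\,|j(h_2)|=3$. Counting preimages near $x_*$ shows that $e$ is the degree of $(h_0,h_1)$. This contradicts Lemma~\ref{lem:four}.
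\end{proof}

\section{The torus of least area}\label{sec:main}

We recall Walter's description of the Wente tori \cite{Wa}, as summarised in \cite[Section 2]{LSR}. Let $K,E$ be the complete elliptic integrals of modulus $\sin\theta$, and $\bar K,\bar E$ those of modulus $\sin\bar\theta$. The angle $\bar\theta=65.35495\ldots^\circ$ is fixed by $2\bar E=\bar K$, and then $\bar K=2.32104\ldots$. For $0<\theta<90^\circ-\bar\theta$ put
\[
\alpha^2=\frac{4\sin2\bar\theta}{\sin2(\theta+\bar\theta)},\qquad\bar\alpha^2=\frac{4\sin2\theta}{\sin2(\theta+\bar\theta)},\qquad M=\tan\theta\tan\bar\theta .
\]
With $\cn=\cn(\alpha\Re z,\sin\theta)$ and $\overline\cn=\cn(\bar\alpha\Im z,\sin\bar\theta)$, the solution is $u=2\operatorname{artanh}(\sqrt M\,\cn\overline\cn)$. The three-lobed Wente torus is the one for which
\begin{equation}\label{eq:rot}
\frac2\pi\sqrt{\frac{\sin2(\theta+\bar\theta)}{\sin2\bar\theta}}\int_0^{\pi/2}\frac{1+M\cos^2\phi}{1-M\cos^2\phi}\,\frac{d\phi}{\sqrt{1-\sin^2\theta\sin^2\phi}}=\frac43 .
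\end{equation}
Its lattice is generated by $6K/\alpha+2i\bar K/\bar\alpha$ and $4i\bar K/\bar\alpha$.

\begin{lemma}\label{lem:wente}
The three-lobed Wente torus has $W<41.6<40\pi/3$.
\end{lemma}

\begin{proof}
The left hand side of \eqref{eq:rot} lies between $R$ and $R/\cos\theta$, where
\[
R=\Bigl(\frac2{\sqrt{1-M}}-1\Bigr)\sqrt{\frac{\sin2(\theta+\bar\theta)}{\sin2\bar\theta}} .
\]
At $\theta=12^\circ$ we have $R/\cos\theta<1.328$, and at $\theta=14^\circ$ we have $R>1.356$. So the solution lies between these two angles.

The differential equation of $\cn$ gives
\[
e^{2u}=1+\alpha^2\sin^2\theta\,\cn^2+\bar\alpha^2\sin^2\bar\theta\,\overline\cn^2+\Delta\log\bigl(1-\sqrt M\,\cn\overline\cn\bigr).
\]
The mean of $\sin^2\theta\,\cn^2$ is $E/K-\cos^2\theta$, and $\alpha^2\cos2\theta+\bar\alpha^2\cos2\bar\theta=4$. Since $A=24K\bar K/(\alpha\bar\alpha)$, we obtain
\[
W=24K\bar K\left[\Bigl(\frac EK-\frac12-\frac{\cos2\theta}4\Bigr)\frac\alpha{\bar\alpha}-\frac{\cos2\bar\theta}4\,\frac{\bar\alpha}\alpha\right].
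\]
The expression in round brackets is at most $\frac14$, because $E/K\leq1-\frac12\sin^2\theta$. Moreover $-\cos2\bar\theta<0.6523$ and $1<\alpha/\bar\alpha<1.3653$, so the square bracket is less than $0.4608$. Finally $K\leq\pi/(2\cos14^\circ)<1.619$. Hence $W<24\cdot1.619\cdot2.3211\cdot0.4608<41.6$.
\end{proof}

Numerically $\theta\approx12.79^\circ$, and the last formula gives $W\approx40.2$. We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $f$ be an immersion of a torus into $\R^3$ with constant mean curvature $H$. Then $H^2\Area(f)<40\pi/3$ if and only if $f$ is the three-lobed Wente torus, up to a similarity of $\R^3$ and a diffeomorphism of the torus. In particular, for given $H$, the three-lobed Wente torus is the unique CMC torus of least area.
\end{theorem}

\begin{proof}
Scale so that $H=1$, and suppose that $W<40\pi/3$. Theorem~\ref{thm:area} gives $d\leq4$. By Theorems~\ref{thm:five}, \ref{thm:four} and~\ref{thm:three} the spectral genus is two. Then $W=dW_0$, and Theorem~\ref{thm:two} excludes $d=4$. So $d=3$, and by (C1) this determines $a$ and $\Lambda$. By Lemma~\ref{lem:smooth} the spectral curve is smooth, so $u$ is determined up to translation. The fundamental forms then determine $f$ up to a rigid motion.

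Thus at most one CMC torus has $W<40\pi/3$. By Lemma~\ref{lem:wente} the three-lobed Wente torus does.
\end{proof}

\end{document}
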